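\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\Bl}{\mathfrak B}
\newcommand{\GG}{\mathbf G}
\newcommand{\TT}{\mathbf T}
\newcommand{\ff}{\mathbf f}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Central periods of Hilbert modular forms]{Central periods of Hilbert modular forms, the icosahedron and representations modulo $11$}
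\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F41, 11F67, 11F33, 22E50}
\keywords{Hilbert modular form, period polynomial, central value, toric period}

\begin{abstract}
We prove the analogue of Zagier's central period conjecture for Hilbert newforms over $\Q(\sqrt5)$ of weight $(k,2)$ or $(k,4)$, for every even $k$. If the level is $1$, or any even power of a prime above $11$, the central $L$-value vanishes only when the root number is $-1$. In weight $(k,2)$ we obtain the same conclusion over $\Q(\sqrt2)$, and likewise over one quartic field.
\end{abstract}
\maketitle

\section{\bf Introduction}

The theory of Eichler, Shimura and Manin collects the critical $L$-values of a cusp form $f$ of weight $k$ on $SL_2(\Z)$ in one polynomial,
$$r_f(X)=\int_0^{i\infty}f(\tau)(\tau-X)^{k-2}\,d\tau .$$
Zagier \cite{Z} expressed the generating function of all eigenforms and their period polynomials as a product of two Kronecker series. Choie \cite{C} took up this circle of ideas for Hilbert modular forms over fields of strict class number one, with $\Q(\sqrt5)$ as the worked example.

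For an eigenform, the Euler product and the functional equation show that every coefficient of the period polynomial is nonzero, except possibly the middle one. That coefficient is a multiple of the central $L$-value, and it vanishes when the root number is $-1$. Zagier conjectured that on $SL_2(\Z)$ it vanishes in no other case; see \cite[Remark 6.3]{Po}. Jin \cite{J} has recently proved this, and Xue \cite{X} has extended the result to families of quadratic twists. Both proofs rest on the description of the Hecke algebra of $SL_2(\Z)$ modulo $2$ by Nicolas and Serre.

It is natural to ask what remains true for Hilbert modular forms. The literal analogue is false. The base change to $\Q(\sqrt5)$ of the eigenform of weight $18$ has root number $+1$ and central value zero. In the positive direction, analytic methods give nonvanishing for a positive proportion of the forms in a family \cite{T}. Apart from forms with complex multiplication and forms coming from $\Q$, we know of no earlier theorem that covers every member of an infinite family of Hilbert newforms of growing weight.

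We prove such a theorem here. Over $\Q(\sqrt5)$, the root number alone decides the vanishing of the central value for all newforms of weight $(k,2)$ or $(k,4)$ whose level is an even power of a prime above $11$, level one included (Theorem \ref{main}).

By Waldspurger's theorem \cite{W}, it suffices to show that a certain Hecke eigenfunction on the sphere does not vanish at the midpoint of an edge of the icosahedron. We regard it as a function on the $11$-adic sphere. Its reduction turns out to be one of six explicit functions, whatever the weight and the level, and none of the six vanishes at that point.

The finiteness comes from the work of Pa\v sk\=unas \cite{Pa} on the centre of the category of representations of $GL_2(\Q_p)$. Three earlier ideas are also related to the argument. Eisenstein congruences have been used to prove nonvanishing since Mazur \cite{Ma}. Restrictions of representations modulo $p$ to tori were studied by Morra \cite{Mo}. Our separation of torus invariants according to a sign is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}.

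Section 2 fixes notation and states the results. Section 3 passes from newforms to functions on the $11$-adic sphere and prepares the representation theory. Section 4 contains the proofs, and Section 5 describes what is left open.

\section{\bf Notations and statement of Main Theorem}

\subsection{Notation}
\begin{itemize}
\item $F=\Q(\sqrt5)\subset\mathbb R$ and $\phi=(1+\sqrt5)/2$. Galois conjugation is written $a\mapsto a'$.
\item $p=11$, and $\p$ is either prime of $F$ above $p$. Thus $F_\p=\Q_p$.
\item $\GG$ is the special orthogonal group over $F$ of $Q=x^2+y^2+z^2$. It equals $B^\times/F^\times$, where $B$ is Hamilton's quaternion algebra over $F$. This algebra ramifies exactly at the real places.
\item $\Gamma\simeq A_5$ is the rotation group of the icosahedron whose six axes are
\begin{equation}\label{axes}
(0,\pm1,\phi),\qquad(\phi,0,\pm1),\qquad(\pm1,\phi,0).
\end{equation}
\item $\mathfrak O\subset B$ is the maximal order spanned by the $120$ unit quaternions above $\Gamma$. The image of $\widehat{\mathfrak O}^\times$ in $\GG(\A_f)$ is $U=K\times U^\p$.
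\item $G=\GG(F_\p)\simeq PGL_2(\Q_p)$ and $K=SO(Q)(\Z_p)\simeq PGL_2(\Z_p)$. The principal congruence subgroups of $K$ are $K_n$.
\item $x_0=(0,0,1)$, and $\TT=F(i)^\times/F^\times$ is its stabilizer in $\GG$.
\item $T=\TT(F_\p)$, and $N$ is the stabilizer of $\{\pm x_0\}$ in $G$. As $p\equiv3\pmod4$, the torus $T$ is unramified and nonsplit, and $N\subset K$.
\item For a representation $Y$ of $N$, we write $Y^\pm$ for the space of $T$-invariant vectors on which $N\smallsetminus T$ acts by $\pm1$.
\item $\HH_\ell$ is the space of harmonic polynomials of degree $\ell$.
\item $W_0$ and $W_1$ are the trivial and the standard representation of $SO(Q)$.
\item $L(f,s)$ is normalized to have centre $1/2$, and $\varepsilon(f)$ is its root number. The quadratic character of $F(i)/F$ is $\chi_{-4}$.
\end{itemize}

\subsection{\bf Statement of Main Theorem}
All newforms are cuspidal, with trivial character and even weights $\ge2$. If $f$ has weight $(k,k')$, level a power of $\p$, and Atkin--Lehner eigenvalue $w_\p$, then
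\begin{equation}\label{root}
\varepsilon(f)=(-1)^{(k+k')/2}\,w_\p .
\end{equation}
In level one $w_\p=1$.

\begin{thm}[\bf Main Theorem]\label{main}
Let $f$ be a Hilbert newform over $\Q(\sqrt5)$ of weight $(k,k')$ with $\min(k,k')\le4$, and of level $\p^{2n}$ with $n\ge0$. If $\varepsilon(f)=+1$, then
$$L(f,1/2)\ne0\qquad\text{and}\qquad L(f\otimes\chi_{-4},1/2)\neq0 .$$
\end{thm}

\begin{thm}\label{second}
The same conclusion holds for newforms of level $\p^{2n}$ and root number $+1$ in the following two cases.
\begin{enumerate}
\item The field is $\Q(\sqrt2)$, the prime $\p$ has norm $7$, and the weight is $(k,2)$.
\item The field is the totally real quartic field of discriminant $725$, the prime $\p$ has norm $11$, and the weight is $(k,2,2,2)$.
\end{enumerate}
\end{thm}

\begin{example}\label{ex}
Take $F=\Q(\sqrt5)$ and level one.
\begin{enumerate}
\item Theorem \ref{main} applies to all eigenforms of weight $(k,2)$ with $k\equiv2\pmod4$, and of weight $(k,4)$ with $4\mid k$. There are $k/60+O(1)$ and $k/20+O(1)$ of them respectively. None has complex multiplication. Since their two weights differ, none is a twist of a base change.
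\item The eigenforms of weight $(2\ell+2,2)$ correspond to the Hecke eigenfunctions $h\in\HH_\ell^\Gamma$. For even $\ell$, Theorem \ref{cong} below gives $h(x_0)\neq0$ and
$$\frac{h\bigl((1,1,1)/\sqrt3\bigr)}{h(x_0)}\equiv1\ \text{ or }\ \frac{16}9$$
modulo each prime above $11$. For $\ell=6,10,12$ this quotient is $16/9$, $-128/81$, $-1024/21141$. The last two numbers are indeed $\equiv1\pmod{11}$.
\end{enumerate}
\end{example}

\begin{rmk}
The theorems also cover parallel weight two in all the levels $\p^{2n}$. If such an $f$ has root number $+1$ and belongs to an abelian variety $A/F$ without complex multiplication, then $A(F)$ is finite by \cite[Theorem B]{Ne}.
\end{rmk}

\section{\bf Periods on the sphere and representations modulo $p$}

We choose the real embedding of $F$ so that the weight is $(2\ell+2,2m+2)$ with $m\in\{0,1\}$. We identify $\mathbb C$ with $\overline\Q_p$ in such a way that this embedding becomes $F\to F_\p$.

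Let $E$ be a finite extension of $\Q_p(i)$, large enough to contain the Hecke eigenvalues of the finitely many forms considered at any one time. Its ring of integers, uniformizer and residue field are $\mathcal O$, $\varpi$ and $\kappa$.

\subsection{\bf Quaternionic forms and the toric period}
Eichler's mass of $\mathfrak O$ is $\zeta_F(-1)/2=1/60=1/|\Gamma|$. Hence $\mathfrak O$ has class number one (see \cite{KV}), that is,
\begin{equation}\label{one}
\GG(\A_f)=\GG(F)\,U,\qquad\GG(F)\cap U=\Gamma .
\end{equation}
Let $\mathcal A_{\ell,m}$ be the space of smooth functions $\ff:\GG(\A_f)/U^\p\to\HH_\ell\otimes W_m$ such that
$$\ff(\gamma g)(\gamma x)=\gamma'\,\ff(g)(x)\qquad(\gamma\in\GG(F)).$$
By \eqref{one}, its $K$-invariant vectors are the $\Gamma$-equivariant harmonic polynomials of degree $\ell$ with values in $W_m$.

Let $f$ be a newform of weight $(2\ell+2,2m+2)$ and level a power of $\p$. Let $X_f\subset\mathcal A_{\ell,m}$ be the subspace on which the Hecke operators prime to $p$ have the eigenvalues of $f$. By the Jacquet--Langlands correspondence and strong multiplicity one, $X_f$ is an absolutely irreducible representation of $G$, namely the component of $f$ at $\p$.

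For $v\in W_m$ we write $v_3$ for the third coordinate of $v$ if $m=1$, and for $v$ itself if $m=0$.

\begin{lem}\label{period}
If $\ff\in X_f$ is $T$-invariant and $\ff(1)(x_0)_3\neq0$, then $L(f,1/2)L(f\otimes\chi_{-4},1/2)\ne0$.
\end{lem}
\begin{proof}
We first show that $\TT(\A_f)=\TT(F)(\TT(\A_f)\cap U)$. Write $t\in\TT(\A_f)$ as $\gamma u$ by \eqref{one}. The pure quaternion $\gamma^{-1}x_0=ux_0$ lies in $\mathfrak O$ and has square $-1$. All such units are conjugate under $\Gamma$. So we may assume $\gamma^{-1}x_0=x_0$, and then $\gamma$ and $u$ lie in $\TT$.

Let $g_1,g_2$ be the two real components of $g\in\GG(\A)$. The function
$$g\longmapsto\bigl(g_2^{-1}\,\ff(g_f)(g_1x_0)\bigr)_3$$
belongs to the automorphic representation of $\GG$ attached to $f$. It is right invariant under $\TT(F\otimes\mathbb R)$ and $\TT(\A_f)\cap U$. It is therefore a nonzero constant on $\TT(\A)$, and its integral over $\TT(F)\backslash\TT(\A)$ is nonzero. Waldspurger's theorem \cite{W} gives the conclusion.
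\end{proof}

The next lemma is a case of known results on toric functionals \cite{Pr}. We give a short proof, in the manner of Edixhoven's comparison of split and nonsplit Cartan subgroups \cite{Ed}.

\begin{lem}\label{test}
If $f$ has level $\p^{2n}$, then $X_f^{w_\p}\neq0$.
\end{lem}
\begin{proof}
For $n=0$ take the $K$-invariant vector. Let $n\geq1$, let $D$ be the diagonal torus of $K$, and put $w_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Conjugation by a diagonal matrix carries $\Gamma_0(p^{2n})$ to $DK_n$ and the Atkin--Lehner element to $w_0$. Hence the character of $K$ on $X_f^{K_n}$ has mean value $w_\p$ on the coset $w_0D$.

The cosets $w_0D$ and $N\smallsetminus T$ both consist of elements of trace zero. The $K$-conjugacy class of such an element is determined by its determinant modulo squares. In either coset, each of the two classes has measure $1/2$. So the character also has mean value $w_\p$ on $N\smallsetminus T$. This mean value is $\dim(X_f^{K_n})^+-\dim(X_f^{K_n})^-$.
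\end{proof}

\subsection{\bf Representations modulo $p$}\label{modp}
In this subsection $p\geq7$ is any prime congruent to $3$ modulo $4$.

Let $\chi$ be the Legendre symbol of the determinant on $K$. The irreducible $\kappa$-representations of $K$, called \emph{weights}, are $\sigma_j$ and $\sigma_j\otimes\chi$, where
$$\sigma_j=\Sym^{2j}\otimes\det{}^{-j}\qquad(0\le j\le(p-1)/2).$$
Let $P\subset G$ be the upper triangular subgroup. We view a character $\theta:\Q_p^\times\to\kappa^\times$ as the character $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)\mapsto\theta(a/d)$ of $P$, and write $\Ind\theta$ for its smooth induction to $G$. Put $\omega(x)=x|x|\bmod p$, $\pi_\omega=\Ind\omega$ and $\Sp=\Ind1/1$. The letter $\eta$ denotes a character of $G$, that is, a character of order at most two of the determinant.

We use the following results.

\smallskip
\noindent{\bf(A)} \cite{BL,Br}. An absolutely irreducible smooth representation of $G$ is of one of four types.
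\begin{itemize}
\item A character $\eta$.
\item $\Sp\otimes\eta$. It contains a single weight, of dimension $p$.
\item An irreducible $\Ind\theta$. It contains $\sigma_j\otimes\chi^e$ exactly when $\theta=\omega^{-j+e(p-1)/2}$ on $\Z_p^\times$. So it contains either one weight of dimension $\ne1,p$, or two weights of dimensions $1$ and $p$.
\item A supersingular representation. It contains two weights, whose dimensions have sum $p+1$.
\end{itemize}

\noindent{\bf(B)} \cite[Theorem 2.3.8]{Em}, \cite[\S\S1.1, 8, 10.1]{Pa}. Admissible smooth representations of $G$ on torsion $\mathcal O$-modules are locally of finite length. The category of representations that are locally of finite length is the product of its blocks. The following sets are blocks:
$$\{\Ind\theta,\ \Ind\theta^{-1}\omega\}\quad(\theta^2\neq1,\omega,\omega^2),\qquad\{\eta,\ \Sp\otimes\eta,\ \pi_\omega\otimes\eta\}.$$
For extensions of smooth $\kappa$-representations of $G$, and with $\theta$ as above,
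\begin{gather*}
\dim\Ext^1(\Ind\theta^{-1}\omega,\Ind\theta)=\dim\Ext^1(\Sp,1)=\dim\Ext^1(\pi_\omega,1)=1,\\
\Ext^1(\pi_\omega,\Sp)=0 .
\end{gather*}
The nonsplit extension of $\Sp$ by $1$ is $\Ind1$. We write $M$ for the nonsplit extension of $\pi_\omega$ by $1$.

\smallskip
\noindent{\bf(C)} \cite[Theorem 1.5, \S\S8, 10]{Pa}. Let $\Bl$ be one of these blocks. Its centre is a local $\mathcal O$-algebra $(R,\m)$ with residue field $\kappa$, which acts functorially on every object of the block. If $J_\tau$ is an injective envelope of $\tau\in\Bl$, the map $R\to\End_G(J_\tau)$ is an isomorphism.

\begin{lem}\label{once}
Let $Y$ belong to one of these blocks and be killed by $\m$.
\begin{enumerate}
\item If the socle $\tau$ of $Y$ is irreducible, then $\tau$ occurs exactly once as a constituent of $Y$.
\item Suppose that the socle is $\eta$ and that $Y$ does not contain $(\Ind1)\otimes\eta$. Then either $Y=\eta$, or $Y$ contains $M\otimes\eta$ and has $\pi_\omega\otimes\eta$ exactly once as a constituent.
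\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $Y$ has finite length. The multiplicity of $\tau$ is the length of $\Hom_G(Y,J_\tau)$. Since $Y$ embeds in the injective object $J_\tau$, this module is a quotient of $\End_G(J_\tau)=R$. It is killed by $\m$, so its length is one.

(2) By (1), $\eta$ is not a constituent of $Y/\eta$. For irreducible $\tau\neq\eta$, the space $\Hom_G(\tau,Y/\eta)$ embeds in $\Ext^1(\tau,\eta)$. By (B) and the hypothesis, the socle of $Y/\eta$ is zero or $\pi_\omega\otimes\eta$. Now apply (1) to $Y/\eta$.
\end{proof}

\begin{lem}\label{sign}
The space $(\Ind\theta)^T$ is a line on which $N\smallsetminus T$ acts by $\theta(-1)$. The pairs $(\dim Y^+,\dim Y^-)$ in the block of $\eta$ are as follows.
$$\begin{array}{c|ccc}
Y&\eta&\Sp\otimes\eta&\pi_\omega\otimes\eta\\ \hline
\eta\text{ unramified}&(1,0)&(0,\le1)&(0,1)\\
\eta\text{ ramified}&(0,0)&(0,1)&(1,0)
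\end{array}$$
\end{lem}
\begin{proof}
The torus $T$ acts simply transitively on $P\backslash G$. So $N\cap P=\{1,w\}$, where $w\notin T$ is conjugate in $P$ to $\operatorname{diag}(-1,1)$. This proves the first assertion. It also gives the last column, since a ramified $\eta$ has $\eta(w)=(\frac{-1}p)=-1$.

An unramified $\eta$ is trivial on $N$, and a ramified $\eta$ is nontrivial on $T$. This gives the first column.

For the middle column, use the exact sequence
$$0\to\eta^T\to((\Ind1)\otimes\eta)^T\to(\Sp\otimes\eta)^T\to H^1(T,\eta).$$
If $\eta$ is ramified, the outer terms vanish. If $\eta$ is unramified, then $(\Sp\otimes\eta)^T$ embeds in $\Hom(T,\kappa)$. This is a line, because $T\simeq\mu_{p+1}\times\Z_p$. The element $w$ inverts $T$, so it acts on this line by $-1$.
\end{proof}

The functors $Y\mapsto Y^\pm$ are left exact. Hence $\dim Y^\pm$ is at most the sum of the corresponding dimensions for the constituents of $Y$.

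\subsection{\bf Functions on the $11$-adic sphere}
Let $\CC_m$ be the space of continuous functions $\Phi:\GG(\A_f)/U^\p\to W_m\otimes E$ with $\Phi(\gamma g)=\gamma'\Phi(g)$ for $\gamma\in\GG(F)$. By \eqref{one}, restriction identifies $\CC_m$ with the space of continuous $\Gamma$-equivariant functions on $K$.

We have $G=\Lambda K$ with $\Lambda=\GG(F)\cap U^\p$, and the matrices $\lambda'$ for $\lambda\in\Lambda$ are $\p$-integral. The supremum norm on $K$ is therefore invariant under right translation by $G$. Let $\CC_m^\circ$ be the unit ball and put $\overline\CC_m=\CC_m^\circ/\varpi$. The representations $\CC_m^\circ/\varpi^r$ of $G$ are smooth and admissible. The Hecke operators prime to $p$ act continuously on $\CC_m$ and commute with $G$.

\begin{lem}\label{socle}
The $K$-socle of $\overline\CC_0$ is $1\oplus\chi$. The $K$-socle of $\overline\CC_1$ is
$$\sigma_3\oplus(\sigma_3\otimes\chi)\oplus\sigma_5\oplus(\sigma_5\otimes\chi).$$
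For each block $\Bl$, the $\Bl$-component of $\overline\CC_m$ is zero or has irreducible $G$-socle $\tau$. If $m=0$, then $\tau$ is a character. If $m=1$, then either $\tau=\Sp\otimes\eta$, or $\tau=\Ind\theta$ with $\theta^2\ne1,\omega,\omega^2$.
\end{lem}
\begin{proof}
The order of $\Gamma$ is prime to $p$, and $\chi$ is trivial on $\Gamma$. By Frobenius reciprocity, the multiplicity of $\sigma_j\otimes\chi^e$ in the socle is the multiplicity in $\HH_j$ of the conjugate of $W_m$. This conjugate is $\mathbf1$ or $\mathbf3'$. As representations of $A_5$, the spaces $\HH_0,\dots,\HH_5$ are
$$\mathbf1,\quad\mathbf3,\quad\mathbf5,\quad\mathbf3'+\mathbf4,\quad\mathbf4+\mathbf5,\quad\mathbf3+\mathbf3'+\mathbf5 .$$
This proves the first two assertions.

An irreducible $G$-subrepresentation $\tau$ contains one of these weights. The weight occurs once, so it determines $\tau$, and $\tau$ is absolutely irreducible.

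For $m=0$, (A) shows that $\tau$ is a character. For $m=1$ the available weights have dimensions $7$ and $11$. By (A), a weight of dimension $11$ forces $\tau=\Sp\otimes\eta$, and the two such weights give different $\eta$. A weight of dimension $7$ forces $\tau=\Ind\theta$ with $\theta=\omega^{-3}$ or $\omega^2$ on $\Z_p^\times$. Then $\theta^{-1}\omega$ equals $\omega^4$ or $\omega^{-1}$ on $\Z_p^\times$. So in all cases distinct $\tau$ lie in distinct blocks.
\end{proof}

Let $Z_\Bl$ be the subrepresentation of the $\Bl$-component of $\overline\CC_m$ that is killed by $\m$. It has the same socle as that component.

Let $V_\ell$ be the dual of $\HH_\ell$, an algebraic representation of $G$. Define a $G$-equivariant map
$$j:X_f\otimes V_\ell\longrightarrow\CC_m,\qquad j(\ff\otimes v)(g)=\langle\ff(g),g_\p v\rangle .$$
Let $\Pi_f$ be the closure of its image. Put $\Theta_f=\Pi_f\cap\CC_m^\circ$, so that $\overline\Pi_f=\Theta_f/\varpi$ is a subrepresentation of $\overline\CC_m$.

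\begin{prop}\label{centre}
There is a block $\Bl$ such that $\overline\Pi_f\subset Z_\Bl$.
\end{prop}
\begin{proof}
We claim that every continuous $G$-endomorphism $e$ of $\Pi_f$ is a scalar. For $\ff\in X_f$ define $\ff_1$ by
$$\langle\ff_1(g),v\rangle=e\bigl(j(\ff\otimes g_\p^{-1}v)\bigr)(g).$$
Then $\ff_1$ is fixed by the stabilizer of $\ff$ in $G$ and satisfies the transformation law of $\mathcal A_{\ell,m}$. It has the Hecke eigenvalues of $f$, because every vector of $\Pi_f$ has them. So $\ff\mapsto\ff_1$ is a $G$-endomorphism of $X_f$, and hence a scalar. Since $e(j(\ff\otimes v))=j(\ff_1\otimes v)$, the claim follows by density.

Thus $\End_G(\Theta_f)=\mathcal O$. The block decompositions of the representations $\Theta_f/\varpi^r$ are compatible and give idempotents of this ring. So only one block $\Bl$ occurs. Its centre acts on $\Theta_f=\varprojlim\Theta_f/\varpi^r$ through a homomorphism of $\mathcal O$-algebras $R\to\mathcal O$. This homomorphism maps $\m$ into $\varpi\mathcal O$.
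\end{proof}

\section{\bf Proofs}

Throughout, $\epsilon=(-1)^m$. We first construct an explicit vector in each nonzero space $Z_\Bl$. We then show that it spans $Z_\Bl^\epsilon$.

\subsection{\bf Six explicit functions}
Let $a$ run over the six vectors \eqref{axes}, and put
$$I_6(x)=\prod_a(a\cdot x),\qquad C_r(x)=\sum_a(a\cdot x)^r\,a'\quad(r=3,5).$$
The polynomial $I_6$ is $\Gamma$-invariant, and $C_r(\gamma x)=\gamma'C_r(x)$ for $\gamma\in\Gamma$. Parametrize the conic $Q=0$ by
$$\nu(s)=\Bigl(i\,\frac{s+s^{-1}}2,\ \frac{s-s^{-1}}2,\ 1\Bigr).$$
Write $[\,\cdot\,]$ for the constant term of a Laurent polynomial in $s$. For a homogeneous equivariant polynomial $H$ put
$$\Psi_H(g)=\bigl[H(g\nu(s))\bigr]\qquad(g\in K).$$

Write $H=H_0+QH_1$ with $H_0$ harmonic of degree $\ell$. The functional $h\mapsto[h(\nu(s))]$ on $\HH_\ell$ is $\TT$-invariant, so it is a multiple of evaluation at $x_0$. Hence $\Psi_H(g)$ is a constant multiple of $H_0(gx_0)$. In particular $\Psi_H\in\CC_m^{(-1)^\ell}$.

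\begin{prop}\label{six}
The functions
\begin{align*}
&1,\quad\tfrac1{11}\Psi_{I_6}&&(m=0),\\
&\Psi_{C_3},\quad\Psi_{C_5},\quad\tfrac1{11}\Psi_{I_6C_3},\quad\tfrac1{11}\Psi_{I_6C_5}&&(m=1)
\end{align*}
lie in $\CC_m^\circ$, and $\Psi(1)_3$ is a unit for each of them. Each nonzero $Z_\Bl$ contains the reduction of one of them, and this reduction lies in $Z_\Bl^\epsilon$.
\end{prop}
\begin{proof}
\emph{Values at $1$.} Put $c_r=(s^{2r}+s^{-2r})/2$ and $u=c_1$. At $\nu(s)$ we have $x^2=-(1+u)/2$, $y^2=-(1-u)/2$ and $z=1$. Substitute this in
\begin{align*}
I_6&=(\phi^2z^2-y^2)(\phi^2x^2-z^2)(\phi^2y^2-x^2),\\
(C_3)_3&=-2\phi z^3-6zy^2+6\phi^2x^2z,\\
(C_5)_3&=2(1-\phi^4)z^5+20\phi^2(x^2-y^2)z^3+10(\phi^4x^4-y^4)z .
\end{align*}
The result is
$$I_6=-\frac{\phi^3}8J,\qquad(C_3)_3=-\sqrt5\,\phi\,(\sqrt5+3u),\qquad(C_5)_3=\frac{\sqrt5\,\phi^2}2(1-\sqrt5u)^2,$$
where
\begin{equation}\label{J}
J=(11+2\sqrt5u-u^2)(\sqrt5u-1)=-\frac{\sqrt5}4c_3+\frac{11}2c_2+\frac{33\sqrt5}4c_1-\frac{11}2 .
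\end{equation}
Thus $[J]=-11/2$, $[Ju]=33\sqrt5/8$ and $[Ju^2]=-11/8$. It follows that
\begin{gather*}
[\sqrt5+3u]=\sqrt5,\qquad[(1-\sqrt5u)^2]=\frac72,\\
[J(\sqrt5+3u)]=11\cdot\frac{5\sqrt5}8,\qquad[J(1-\sqrt5u)^2]=-11\cdot\frac{39}8 .
\end{gather*}
So each of the six functions has $\Psi(1)_3$ a unit.

\emph{Integrality.} This is clear for $1$, $\Psi_{C_3}$ and $\Psi_{C_5}$. By \eqref{J}, $I_6(\nu(s))$ is congruent modulo $11$ to a unit times $s^6+s^{-6}$. If $s\in\overline{\mathbb F}_{11}$ and $s^{12}=-1$, then $s^{11}=-s^{-1}$. Since $i^{11}=-i$, the point $\nu(s)$ is then rational over $\mathbb F_{11}$. These twelve points are all the $\mathbb F_{11}$-points of the conic, so $K$ permutes them.

Hence, for every $g\in K$, the Laurent polynomial $I_6(g\nu(s))$ is congruent modulo $11$ to a multiple of $s^6+s^{-6}$. On the other hand, $C_r(g\nu(s))$ involves only powers $s^e$ with $|e|\le5$. The constant terms defining $\Psi_{I_6}$, $\Psi_{I_6C_3}$ and $\Psi_{I_6C_5}$ are therefore divisible by $11$.

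\emph{Blocks.} The constant function lies in $Z_\Bl^+$ for the block of the trivial representation. The other five functions have
$$(\ell,m)=(6,0),\ (3,1),\ (5,1),\ (9,1),\ (11,1).$$
The character table of $A_5$ shows that $\mathcal A_{\ell,m}^K$ is a line in each case. So $H_0$ is a vector $\ff\in X_f^K$ for a level one newform $f$, and $\Psi_H\in j(\ff\otimes V_\ell)$. By Proposition \ref{centre}, the reduction of our function lies in $Z_\Bl^\epsilon$, where $\Bl$ is the block of $\overline\Pi_f$.

The representation $\overline\Pi_f$ contains the reduction of a $K$-stable lattice in $V_\ell\simeq\Sym^{2\ell}\otimes\det^{-\ell}$. For $\ell=3,5$ this reduction is $\sigma_\ell$. For $\ell=6,9,11$, multiplication by $X^pY-XY^p$ gives the constituent $\sigma_{\ell-6}\otimes\chi$. The quotient is a principal series of $PGL_2(\mathbb F_{11})$, with constituents of dimensions $3$ and $9$. By Lemma \ref{socle}, no weight of dimension $3$ or $9$ occurs in the socle of $\overline\CC_m$.

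So the five representations $\overline\Pi_f$ contain the weights
$$\chi,\quad\sigma_3,\quad\sigma_5,\quad\sigma_3\otimes\chi,\quad\sigma_5\otimes\chi$$
respectively. Together with the constants, these are all the weights of Lemma \ref{socle}. Every nonzero $Z_\Bl$ contains one of them.
\end{proof}

\subsection{\bf Multiplicity one}

\begin{prop}\label{mult}
For $m=0,1$ and every block $\Bl$, we have $\dim Z_\Bl^\epsilon\le1$.
\end{prop}
\begin{proof}
Assume that $Z=Z_\Bl$ is nonzero. By Lemmas \ref{socle} and \ref{once}, its socle $\tau$ is irreducible and occurs only once in $Z$. We use Lemma \ref{sign} in each of the five possible cases.

\smallskip
\noindent{\bf(1)} $m=0$, and $\tau=\eta$ is unramified. In this block only $\eta$ has a nonzero vector of sign $+$. So $\dim Z^+\le1$.

\smallskip
\noindent{\bf(2)} $m=0$, and $\tau=\eta$ is ramified. The representation $(\Ind1)\otimes\eta$ contains a weight of dimension $p$, so it does not embed in $\overline\CC_0$. By Lemma \ref{once}(2), $\pi_\omega\otimes\eta$ occurs at most once in $Z$. No other member of the block has a nonzero vector of sign $+$. So $\dim Z^+\le1$.

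\smallskip
Before continuing, we deduce that
\begin{equation}\label{Mminus}
M^-=0 .
\end{equation}
Case (2) does occur, since $\overline\CC_0$ contains the weight $\chi$ and the proof of Proposition \ref{six} places it in some $Z_\Bl$. The socle of this $Z_\Bl$ is not the trivial representation's block component: if it were unramified, it would contain the weight $1$, and case (1) would make the reduction of $\frac1{11}\Psi_{I_6}$ constant. That is false, because $\Psi_{I_6}$ is a multiple of the harmonic polynomial
\begin{equation}\label{P6}
Q^3+21\phi^{-3}I_6 ,
\end{equation}
whose values at $x_0$ and at $(1,1,1)/\sqrt3\in Kx_0$ are $1$ and $16/9\not\equiv1$.

In case (2) we thus have $Z^+\ne0$, while $\eta^+=0$. By Lemma \ref{once}(2), $Z$ contains $M\otimes\eta$. Multiplying by $\chi$, we realize the restriction of $M$ to $K$ in the space of functions on $\Gamma\backslash K$.

Let $\Phi\in M^-$. Its image in $\pi_\omega$ is $T$-invariant. It is therefore $K_1$-invariant, by the decomposition $K=(P\cap K)T$. So $h\mapsto h\Phi-\Phi$ is a homomorphism $K_1\to\kappa$. This homomorphism factors through $K_1/K_2=\mathbb F_p^3$. It is invariant under conjugation by $T$, so it is a multiple of the third coordinate. It also vanishes on $T\cap K_1$, whose image is $\mathbb F_px_0$. Hence it is zero.

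Thus $\Phi$ is an odd $\Gamma$-invariant function on $K/TK_1$, which is the sphere $Q=1$ over $\mathbb F_{11}$. This sphere has $110$ points. A stabilizer in $\Gamma$ lies in a cyclic group of order $12$, so it has order $1$, $2$ or $3$. A nontrivial rotation fixes at most two points. So there is at most one orbit of size $30$ and at most one of size $20$, and the orbits must have sizes $60$, $30$ and $20$. The map $x\mapsto-x$ permutes the orbits, so it preserves each of them. Hence $\Phi=0$, which proves \eqref{Mminus}.

\smallskip
\noindent{\bf(3)} $m=1$, and $\tau=\Ind\theta$. Put $\tau_1=\Ind\theta^{-1}\omega$. By (B), the socle of $Z/\tau$ is zero or $\tau_1$. Lemma \ref{once}(1) then shows that $Z$ has length at most two. The lines $\tau^T$ and $\tau_1^T$ have opposite signs. So $\dim Z^-\le1$.

\smallskip
\noindent{\bf(4)} $m=1$, and $\tau=\Sp\otimes\eta$ with $\eta$ ramified. In this block only $\tau$ has a nonzero vector of sign $-$. So $\dim Z^-\le1$.

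\smallskip
\noindent{\bf(5)} $m=1$, and $\tau=\Sp\otimes\eta$ with $\eta$ unramified. The quotient $Z/\tau$ does not have $\tau$ as a constituent. Since $\Ext^1(\pi_\omega,\Sp)=0$, its socle is a sum of copies of $\eta$. So $Z/\tau$ embeds in a product of copies of $J_\eta$.

Let $Y$ be a nonzero projection of $Z/\tau$ to one factor. It has socle $\eta$, is killed by $\m$, and has no constituent $\Sp\otimes\eta$. By Lemma \ref{once}, $Y$ is $\eta$ or $M\otimes\eta$. As $\eta$ is trivial on $N$, \eqref{Mminus} gives $Y^-=0$. Hence $(Z/\tau)^-=0$, and $Z^-=\tau^-$ has dimension at most one.
\end{proof}

\subsection{\bf Proof of Theorem \ref{main} (Main Theorem)}
We first record the congruence that the two propositions give.

\begin{thm}\label{cong}
Let $f$ be a newform of weight $(2\ell+2,2m+2)$, with $m\in\{0,1\}$ and level a power of $\p$. Let $\Phi\in\Pi_f^\epsilon$ have norm one. Then $\Phi$ is congruent modulo $\varpi$ to a unit multiple of one of the functions in Proposition \ref{six}. In particular $\Phi(1)_3$ is a unit.
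\end{thm}
\begin{proof}
By Proposition \ref{centre}, the reduction of $\Phi$ is a nonzero vector in some $Z_\Bl^\epsilon$. By Propositions \ref{six} and \ref{mult}, this space is spanned by the reduction of one of the listed functions.
\end{proof}

Now let $f$ be as in Theorem \ref{main}, with $\varepsilon(f)=1$. Lemma \ref{test} provides a nonzero $\ff\in X_f^{w_\p}$. Put
$$\Phi(g)=\ff(g)(g_\p x_0).$$
This function lies in $\Pi_f$. It is nonzero, because a nonzero homogeneous polynomial cannot vanish on an open subset of the sphere.

The function $\Phi$ is $T$-invariant, and $N\smallsetminus T$ acts on it by $(-1)^\ell w_\p$. By \eqref{root} this sign is $(-1)^m=\epsilon$. After scaling, Theorem \ref{cong} gives $\ff(1)(x_0)_3=\Phi(1)_3\ne0$. Lemma \ref{period} completes the proof. \qed

\medskip
The congruence in Example \ref{ex}(2) is the case $m=0$ of Theorem \ref{cong}, evaluated at the two points used after \eqref{P6}.

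\subsection{\bf Proof of Theorem \ref{second}}
In both cases $m=0$. The algebra $B=(-1,-1)_F$ again ramifies exactly at the real places, and $\varepsilon(f)=(-1)^\ell w_\p$. Only cases (1) and (2) of Proposition \ref{mult} are needed, and these do not use \eqref{Mminus}. It remains to check \eqref{one}, the first step of Lemma \ref{period}, Lemma \ref{socle} and Proposition \ref{six}.

The quartic field contains $\sqrt5$, has class number one, and has $\zeta_F(-1)=2/15$. Extending scalars in $\mathfrak O$ gives a maximal order of mass $2^{-3}\cdot2/15=1/60$. So \eqref{one} holds with the same group $\Gamma$ (see also \cite{KV}). The rest of the proof is unchanged.

For $F=\Q(\sqrt2)$, take $p=7$. Let $\Gamma\simeq S_4$ be the rotation group of the cube, and let $\mathfrak O$ be the maximal order spanned by the $48$ unit quaternions above it. Its mass is $\zeta_F(-1)/2=1/24$, so \eqref{one} holds.

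In Lemma \ref{period}, the quaternion $x=\gamma^{-1}x_0=ux_0$ satisfies $(1+x)/\sqrt2\in\mathfrak O$, because $x_0$ does. So $x$ is again conjugate to $x_0$ under $\Gamma$.

The spaces $\HH_1,\HH_2,\HH_3$ have no $\Gamma$-invariants. The character $\chi$ is trivial on $\Gamma$, whose elements lift to quaternions of norm one. This gives Lemma \ref{socle}.

Finally, $\HH_4^\Gamma$ is spanned by $h=5(x^4+y^4+z^4)-3Q^2$. The function $g\mapsto h(gx_0)$ is integral on $K$, and its value at $1$ is $2$. The reduction of $V_4$ has constituents $\chi$ and two weights of dimensions $3$ and $5$. So this function replaces $\frac1{11}\Psi_{I_6}$ in Proposition \ref{six}. \qed

\section{\bf Conclusion}

Over $\Q$, Jin's theorem completed the list of vanishing coefficients in the period polynomial of a level one eigenform. The theorems above do the same for the critical values of infinite families of Hilbert newforms that do not come from $\Q$. For a fixed second weight, the whole family is controlled by finitely many lines modulo $p$, and one eigenform of small weight suffices to test each line.

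We have not treated odd powers of $\p$, and we have not settled the case where both weights are large. The example of weight $(18,18)$ shows that some restriction on the weights is necessary. For second weight at least $6$, the relevant lines are no longer all detected in one-dimensional spaces of forms, and we do not know whether their periods are always nonzero. Whether every level one eigenform over $\Q(\sqrt5)$ with both weights divisible by $4$ has nonzero central period remains open.

\end{document}
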